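\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,bm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\ba}{\bar\alpha}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\capa}{cap}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{$N$-player games and mean field games of collisions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
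We consider $N$ players who steer Brownian spheres in dimension $d\ge2$, observe one another, and pay a penalty and leave the game when they collide. The diameter follows Smoluchowski's scaling, far below the distance between neighbours. We identify the limit: a mean field game system with local coupling, whose coefficients are given explicitly by a two-player game of mutual avoidance. For every penalty, each solution of the system yields approximate closed-loop Nash equilibria. If the penalty is below a dimensional constant, then for every horizon and every density the solution is unique, and all closed-loop Nash equilibria converge to it at an algebraic rate. The equilibrium strategies concentrate a positive amount of energy on binary encounters, and cannot be replaced by feedbacks bounded uniformly in $N$.
\end{abstract}

\maketitle
{\small\noindent\textbf{AMS}: 49N80, 91A15, 91A16, 60K35, 82C22.}

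\section{Introduction}

Mean field games (MFGs), introduced by Lasry and Lions \cite{LL} and by Huang, Malham\'e and Caines \cite{HMC}, replace a game between many similar players with a control problem for one player who faces the distribution of the others. The replacement needs two justifications. A solution of the MFG should give approximate equilibria of the $N$-player game, and equilibria of the $N$-player game should converge to solutions of the MFG. The second question, known as the convergence problem, is most delicate for closed-loop equilibria, in which the players observe and react to each other. For regular nonlocal couplings it was solved by Cardaliaguet, Delarue, Lasry and Lions \cite{CDLL} under monotonicity, and by Lacker \cite{La} in terms of weak equilibria.

In models of crowds the coupling is local: what matters to a player is the density at her own position. Several works derive such a coupling from an interaction of vanishing range $\eps$. Cardaliaguet \cite{Ca} proved convergence of the Nash system for monotone couplings when $\eps$ decreases slowly. Flandoli, Ghio and Livieri \cite{FGL}, whose paper is our starting point, used the moderate scaling $\eps=N^{-\beta/d}$ of Oelschl\"ager \cite{Oe} and constructed approximate equilibria for $\beta<1/2$. Djete \cite{Dj} recently obtained both directions, for bounded coefficients, whenever $N\eps^d\to\infty$. In these works a player responds to an average over a diverging number of neighbours, and no single neighbour matters to her. A pedestrian, however, steps aside to avoid one particular person. Our aim is to derive an MFG from a game in which the players do the same.

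\emph{The model.} The players move on the torus $\T^d$, $d\ge2$, according to
\begin{equation}\label{eq:state}
dX^i_t=\big(b(t,X^i_t)+\alpha^i_t\big)\,dt+dW^i_t,\qquad i=1,\dots,N.
\end{equation}
The strategy $\alpha^i$ may depend on the past of all the players. When two active players come within distance $\eps$ they collide, and both cease to be active. If $\tau_i$ is her collision time, player $i$ minimizes
\begin{equation}\label{eq:cost}
J_i(\bm\alpha)=\E\Big[\int_0^T\tfrac12|\alpha^i_t|^2dt+\kappa\one_{\{\tau_i\le T\}}+g(X^i_T)\one_{\{\tau_i>T\}}\Big].
\end{equation}
For uncontrolled players, the probability of a collision stays away from $0$ and $1$ when $N\capa(\eps)=\lambda$ is fixed, where $\capa(\eps)$ is the capacity of a ball of radius $\eps$. We work in this scaling. For $d\ge3$ it corresponds to $\beta=d/(d-2)>1$, and in the plane $\eps$ is exponentially small in $N$. An encounter lasts a time of order $\eps^2$ and can be changed by a control of order $\eps^{-1}$, at a cost of order one. The players therefore have reason to dodge each other, and their dodging changes the macroscopic equations. The limit turns out to be
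\begin{equation}\label{eq:mfg}
\begin{cases}
-\partial_tu-\frac12\Delta u-b\cdot\nabla u+\frac12|\nabla u|^2=\lambda\,m\,F(\kappa-u),\\[2pt]
\partial_tm-\frac12\Delta m+\dv\big(m(b-\nabla u)\big)=-\lambda\,m^2R(\kappa-u),\\[2pt]
m(0)=m_0,\qquad u(T)=g,
\end{cases}
\end{equation}
where
\begin{equation}\label{eq:FR}
F(z)=\tfrac23\big(1-e^{-3z/2}\big),\qquad R(z)=\tfrac13\big(e^{-z/2}+e^{-z}+e^{-3z/2}\big).
\end{equation}
Inserting the uncontrolled collision rate in the usual mean field recipe would give $F(z)=z$ and $R=1$ instead.

We prove the following results.
\begin{itemize}
\item The $N$-player game has a Markovian Nash equilibrium, and \eqref{eq:mfg} has a smooth solution, for all $\kappa$, $\lambda$ and $T$; see Theorems \ref{th:exN} and \ref{th:exMFG}.
\item For all $\kappa$, $\lambda$ and $T$, every solution of \eqref{eq:mfg} yields approximate closed-loop Nash equilibria whose densities and costs approach that solution; see Theorem \ref{th:approx}.
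\item There is $\kappa_0>0$, depending only on $d$, such that for $\kappa\le\kappa_0$ the solution of \eqref{eq:mfg} is unique and \emph{every} closed-loop Nash equilibrium converges to it at an algebraic rate. The convergence concerns densities, values and strategies. There is no restriction on $T$, $\lambda$ or $b$, and the equilibria need not be symmetric or Markovian. This is our main result; see Theorem \ref{th:main}.
\item For $\kappa\le\kappa_0$ and $g\not\equiv\kappa$, the players spend a positive and explicit amount of energy on dodging. As a consequence, strategies bounded uniformly in $N$, such as the mean field feedback $-\nabla u(t,X^i_t)$, are not approximate equilibria; see Corollary \ref{cor:energy}.
\end{itemize}
We do not know whether all equilibria converge when $\kappa$ is large. The value of $\kappa_0$ and the exponent in the rate given by our proof are small, and we have not tried to optimize them.

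Without controls, the model is the system of annihilating Brownian spheres of Sznitman \cite{Sz}. Kinetic limits in the same scaling were obtained for coagulating particles by Lang and Nguyen \cite{LN} and by Hammond and Rezakhanlou \cite{HR}. From this literature we take the use of two-body correctors, and the use of translated Green functions to compare densities at different scales. Our corrector has the product form of Jastrow's trial functions \cite{Ja}. The scaling is also the Gross--Pitaevskii scaling of the Bose gas \cite{LSY}, whose ground state can be read as the solution of a cooperative control problem \cite{ADRU}. On the side of games, Campi and Fischer \cite{CF} studied absorption at a fixed boundary. Carmona, Cerenzia and Palmer \cite{CCP} found explicitly solvable ergodic games, with vanishing noise, in which nearest neighbours affect the limit. The factor $3/2$ in \eqref{eq:FR} has the same algebraic origin as the one in their closed-loop equilibria. We know of no earlier convergence theorem for closed-loop equilibria in Smoluchowski's scaling.

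The difficulty is that an equilibrium is not explicit, and that its drifts are large enough to create correlations of order one between nearby players. We use neither a master equation nor monotonicity. As in \cite{CDLL}, we compare the value of each player with an approximate value along the equilibrium trajectories, and the argument has three parts. First, optimality bounds the conditional energy of each player, and this shows that encounters of three or more players are negligible. Second, a forward estimate bounds the error in the density by the error in the strategies. It relies on a generalized relative entropy, in the sense of \cite{MMP}, for an empirical measure in which each player is weighted by her chance of surviving her current encounter. Third, a backward estimate bounds the error in the strategies by $\kappa^2$ times the error in the density. It relies on a weight of Hardy type that absorbs the singular influence of a player on her partner. The constants linking the last two estimates do not depend on $T$ or $\lambda$.

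\emph{Structure of the paper.} Section \ref{sec:prelim} contains the notation and the assumptions. Sections \ref{sec:N} and \ref{sec:mfg} describe the $N$-player game and the limit game. Section \ref{sec:particles} proves a law of large numbers for controlled colliding particles. Section \ref{sec:approx} constructs approximate equilibria, and Section \ref{sec:conv} proves the convergence of equilibria. The two existence theorems are proved in the Appendix.

\section{Preliminaries and assumptions}\label{sec:prelim}

Let $d\ge2$ and $T>0$. We write $|x|$ for the distance of $x\in\T^d=\mathbb R^d/\mathbb Z^d$ from the origin, $\|\cdot\|_p$ for the norm of $L^p(\T^d)$, and $[[N]]=\{1,\dots,N\}$. For finite measures on $\T^d$, $\mathbf d(\mu,\nu)$ is the supremum of $\int\phi\,d(\mu-\nu)$ over $1$-Lipschitz functions with $|\phi|\le1$. With $\omega_d$ the area of the unit sphere, set
\[
\capa(\eps)=(d-2)\,\omega_d\,\eps^{d-2}\quad(d\ge3),\qquad \capa(\eps)=2\pi/\log(1/\eps)\quad(d=2).
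\]
The following assumptions hold throughout.
\begin{itemize}
\item[(H1)] $b:[0,T]\times\T^d\to\mathbb R^d$ is smooth, and $m_0$ is a smooth, strictly positive probability density.
\item[(H2)] $\kappa>0$, and $g$ is smooth with $0\le g\le\kappa$.
\item[(H3)] The diameter $\eps=\eps_N$ satisfies $N\capa(\eps_N)=\lambda$ for a fixed $\lambda>0$.
\item[(H4)] Strategies are bounded by a finite constant $K_N$, and $K_N\eps_N\to\infty$.
\end{itemize}
By (H2), a collision is the worst outcome. By (H4), the bound on the strategies does not prevent dodging, and $K_N$ may grow arbitrarily fast.

The proofs use three auxiliary lengths $\eps\ll r\ll\ell\ll L\ll1$ and an exponent $\theta$:
\begin{equation}\label{eq:scales}
r=N^{-\frac1{d-1}},\qquad \ell=N^{-\frac1{10d}},\qquad L=\ell^{\frac1{9d+21}},\qquad \theta=\frac1{200\,d\,(9d+21)}.
\end{equation}
They are chosen so that
\begin{equation}\label{eq:scales2}
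Nr^d=r\le\ell,\qquad \ell^{-2d}/N\le\ell^2,\qquad L^{-3d-6}\ell^{1/3}=L,\qquad N^{5\theta}=L^{-1/4}\le\ell^{-1/6}.
\end{equation}
We always take $N$ large. The letter $C$ denotes a constant that may depend on the data, on the solution of \eqref{eq:mfg} under consideration and on the number $\Lambda$ of Definition \ref{def:reg}, but not on $N$ or otherwise on the strategies.

We shall use Khasminskii's inequality, which follows by iterated conditioning: if $\phi\ge0$ is progressively measurable and $\E[\int_t^T\phi\,|\,\mathcal F_t]\le c$ for all $t$, then
\begin{equation}\label{eq:khas}
\E\Big[\Big(\int_0^T\phi_t\,dt\Big)^n\Big]\le n!\,c^n\qquad\text{for all }n\ge1.
\end{equation}

\section{$N$-player games}\label{sec:N}

Let $\bm X=(X^1,\dots,X^N)$ be the canonical process on $C([0,T];\T^d)^N$. Under $\PP_0$ the $X^i$ are independent, start with law $m_0$, and solve \eqref{eq:state} with zero control. Let $(\mathcal F_t)$ be the completed canonical filtration. A \emph{strategy} is a progressively measurable $\mathbb R^d$-valued process bounded by $K_N$, and a \emph{profile} $\bm\alpha=(\alpha^1,\dots,\alpha^N)$ is a vector of strategies. Girsanov's theorem gives a measure $\PP^{\bm\alpha}$, equivalent to $\PP_0$, under which \eqref{eq:state} holds with independent Wiener processes $W^i$. We write $\PP$ and $\E$ when the profile is clear.

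All players start active. Whenever two active players are at distance at most $\eps$, time $0$ included, both become inactive. Inactive players keep moving but no longer collide. Let $\tau_i\in[0,T]\cup\{\infty\}$ be the time at which $i$ becomes inactive, and put
\[
A_t=\{i:\tau_i>t\},\qquad \mu_t=\frac1N\sum_{i\in A_t}\delta_{X^i_t},\qquad \tau_{ij}=\inf\{t:|X^i_t-X^j_t|\le\eps\}.
\]
The time $\tau_{ij}$ depends on two paths only. We have $\tau_i\wedge\tau_j\le\tau_{ij}$, and
\begin{equation}\label{eq:tau}
\tau_i\le T\quad\Longrightarrow\quad\tau_i=\tau_k=\tau_{ik}\ \text{ for some }k\ne i.
\end{equation}

\begin{definition}[Nash equilibria]
Let $[\bm\alpha^{-i},\beta]$ be the profile in which $\beta$ replaces $\alpha^i$. The Nash gap of player $i$ is $\gamma_i=J_i(\bm\alpha)-\inf_\beta J_i([\bm\alpha^{-i},\beta])$, and the mean gap is $\bar\gamma=\frac1N\sum_i\gamma_i$. The profile is a $\gamma$-Nash equilibrium if $\max_i\gamma_i\le\gamma$, and a Nash equilibrium if $\max_i\gamma_i=0$.
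\end{definition}

It is convenient to work with rewards. Put $\Gamma^i=(\kappa-g(X^i_T))\one_{\{\tau_i>T\}}\in[0,\kappa]$, so that $\kappa-J_i=\E[\Gamma^i-\frac12\int_0^T|\alpha^i|^2]$. Let $\Pi$ be the projection onto the closed ball of radius $K_N$.

\begin{lemma}[Best responses]\label{lem:br}
For any profile and any $i$, the optimal reward-to-go $Y^i$ of player $i$ against $\bm\alpha^{-i}$ is continuous, takes values in $[0,\kappa]$, vanishes from $\tau_i$ on, and satisfies $Y^i_T=\Gamma^i$ and
\begin{equation}\label{eq:Y}
dY^i=\big(\tfrac12|\alpha^i|^2-G^i\big)dt+\sum_jZ^{ij}\cdot dW^j,\qquad G^i\ge\tfrac12|\alpha^i-\Pi Z^{ii}|^2,\qquad\E\int_0^TG^i\,dt=\gamma_i.
\end{equation}
\end{lemma}

\begin{proof}
Let $W^{0,j}$ be the Wiener processes of $\PP_0$. The backward equation
\begin{equation}\label{eq:bsde}
-dY^i=\Big(\max_{|a|\le K_N}\big(a\cdot Z^{ii}-\tfrac12|a|^2\big)+\sum_{j\ne i}\alpha^j\cdot Z^{ij}\Big)dt-\sum_jZ^{ij}\cdot dW^{0,j},\qquad Y^i_T=\Gamma^i,
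\end{equation}
has a Lipschitz driver and a bounded terminal value. It therefore has a unique solution, with moments of all orders \cite{EPQ}. Under $\PP^{[\bm\alpha^{-i},\beta]}$ the drift of $Y^i$ is $\frac12|\beta|^2-G(\beta)$, where
\[
G(\beta)=\tfrac12|\beta-Z^{ii}|^2-\tfrac12|\Pi Z^{ii}-Z^{ii}|^2\ge\tfrac12|\beta-\Pi Z^{ii}|^2,\qquad G(\Pi Z^{ii})=0.
\]
Hence $Y^i_t$ is the maximum over $\beta$ of the conditional expectation of $\Gamma^i-\frac12\int_t^T|\beta|^2$. The choice $\beta=0$ shows that $Y^i\ge0$, and the other assertions follow with $G^i=G(\alpha^i)$.
\end{proof}

In particular, $\kappa-Y^i_0$ is the lowest cost that player $i$ can achieve given the initial positions. At a Nash equilibrium it is her conditional equilibrium cost.

\begin{theorem}\label{th:exN}
The game has a Nash equilibrium of the form $\alpha^i_t=a^i(t,A_t,\bm X_t)$.
\end{theorem}
\begin{proof}
See Appendix \ref{app:N}.
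\end{proof}

Our estimates apply to the following class of profiles.

\begin{definition}\label{def:reg}
A profile is $\Lambda$-regular if $\E\exp\big(40\,\theta^{-2}\int_0^T|\alpha^i_t|^2dt\big)\le\Lambda$ for every $i$.
\end{definition}

\begin{lemma}\label{lem:reg}
If $\kappa\le\theta^2/160$, every Nash equilibrium is $2$-regular.
\end{lemma}
\begin{proof}
At an equilibrium $G^i=0$, so \eqref{eq:Y} gives $\E[\int_t^T|\alpha^i|^2\,|\,\mathcal F_t]\le2\kappa$. Expand the exponential and use \eqref{eq:khas}.
\end{proof}

\section{Mean field games}\label{sec:mfg}

\begin{definition}[MFG solution]
A solution of \eqref{eq:mfg} is a pair $(u,m)$ of smooth functions on $[0,T]\times\T^d$ that satisfies the system, with $0\le u\le\kappa$ and $m>0$.
\end{definition}

\begin{theorem}\label{th:exMFG}
System \eqref{eq:mfg} has a solution.
\end{theorem}
\begin{proof}
See Appendix \ref{app:mfg}.
\end{proof}

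From now on we fix a solution, and we set $z=\kappa-u\in[0,\kappa]$ and $\bar b=b+\nabla z$. The function $z$ is what a player stands to lose in a collision. It solves
\begin{equation}\label{eq:z}
\partial_tz+\tfrac12\Delta z+b\cdot\nabla z+\tfrac12|\nabla z|^2=\lambda mF(z).
\end{equation}

\subsection{The two-player encounter}
We first explain where $F$ and $R$ come from. During an encounter $z$ is almost constant. Suppose that both players have reward $v(y)$, where $y$ is their relative position, so that their controls are $\pm\nabla v$. The Nash system reduces to $\Delta v+\frac32|\nabla v|^2=0$, with $v=0$ at contact and $v=z$ far away. Thus $e^{3v/2}$ is harmonic. In terms of the harmonic function $p(y)$ equal to $0$ at contact and to $1$ far away, the reward, its slope and the probability of escaping a collision are
\[
\Psi(z,p)=\tfrac23\log\big(1+(e^{3z/2}-1)p\big),\qquad s=\partial_p\Psi,\qquad \chi(z,p)=\frac{\int_0^pe^{-2\Psi(z,p')}dp'}{\int_0^1e^{-2\Psi(z,p')}dp'}.
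\]
The proofs use only the following elementary facts. These functions are smooth on $[0,\kappa]\times[0,1]$, $\Psi$ and $\chi$ vanish at $p=0$, and
\begin{equation}\label{eq:ident}
\begin{aligned}
\partial_ps&=-\tfrac32s^2,&\qquad\Psi(z,1)&=z,&\qquad s(z,1)&=F(z),\\
\chi_{pp}&=-2s\chi_p,&\chi(z,1)&=1,&\chi_p(z,1)&=R(z).
\end{aligned}
\end{equation}
Moreover $0\le\Psi\le z$, $0\le\chi\le1$, $0\le F\le\kappa$, $R\ge e^{-3\kappa/2}$ and $0\le s\le\bar s:=\frac23(e^{3\kappa/2}-1)$. If $\kappa\le\frac12$, then $\bar s\le2\kappa$.

\subsection{The avoidance strategies}
Fix a smooth radial probability density $\xi$ supported in $\{|x|\le\frac12\}$. Put $\xi_\ell=\ell^{-d}\xi(\cdot/\ell)$, define $\xi_L$ likewise, and let $\eta=\xi_\ell*\xi_\ell$. Define the radial functions
\[
U(y)=\int_{|y|}^\infty\Big(1-\int_{|x|\le\varsigma}\eta(x)\,dx\Big)\frac{d\varsigma}{\omega_d\,\varsigma^{d-1}},\qquad h=\min\Big\{1,\frac U{U(\eps)}\Big\}.
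\]
Both are supported in $\{|y|\le\ell\}$, and $h=1$ on $\{|y|\le\eps\}$. Since $U(\eps)=1/\capa(\eps)+O(\ell^{-d})$, the number $\lambda_N=N/U(\eps)$ equals $\lambda+O(\ell^{-d}/N)$. For $|y|>\eps$ we have
\begin{equation}\label{eq:h}
\Delta h=\frac{\lambda_N}N\,\eta,\qquad|\nabla h(y)|\le\frac CN|y|^{1-d}\le\frac C\eps.
\end{equation}
Integration in polar coordinates gives
\begin{equation}\label{eq:hint}
\|h\|_1\le\frac{C\ell^2}N,\qquad\|\nabla h\|_1\le\frac{C\ell}N,\qquad\|\nabla h\|_2^2\le\frac CN,\qquad\int_{|y|>r}|\nabla h|^2\le\frac{C\ell}N.
\end{equation}
We write $h_{ij}$, $\nabla h_{ij}$ and $\eta_{ij}$ for the values of $h$, $\nabla h$ and $\eta$ at $X^i_t-X^j_t$.

Two active players are \emph{partners} if they are within distance $r$ of each other and no third active player is within distance $r$ of either. Let $i^*$ be the partner of $i$, with $i^*=i$ if she has none. The map $i\mapsto i^*$ is an involution of $A_t$. For $i\in A_t$ set
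\[
p^i=\prod_{j\in A_t\setminus\{i\}}(1-h_{ij}),\qquad q^i=\one_{\{i^*\ne i\}}\nabla h_{ii^*},\qquad\rho^i=(\eta*\mu_t)(X^i_t).
\]
Note that $q^{i^*}=-q^i$. In formulas concerning player $i$, functions of $(t,x)$ are evaluated at $(t,X^i_t)$, and $s^i=s(z,p^i)$, $\chi^i=\chi(z,p^i)$. The \emph{avoidance strategy} is
\begin{equation}\label{eq:abar}
\ba^i=\nabla z-s^iq^i\quad\text{for }t<\tau_i,\qquad\ba^i=0\quad\text{for }t\ge\tau_i.
\end{equation}
It is the mean field feedback $-\nabla u$ plus a push away from the partner. By \eqref{eq:h} and (H4), $|\ba^i|\le K_N$.

We set $p^i=0$ from $\tau_i$ on. If $0<\tau_i\le T$, then $p^i$ is continuous at $\tau_i$, because one of its factors tends to zero.

\section{Colliding particles}\label{sec:particles}

In this section $\bm\alpha$ is any $\Lambda$-regular profile and $\kappa$ is arbitrary. For a family of processes $(\phi^i)$ we write
\[
\av{\phi^i}=\frac1N\sum_{i=1}^N\E\int_0^{T\wedge\tau_i}\phi^i_t\,dt.
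\]
Put $\delta^i=\alpha^i-\ba^i$, $\mu^\ell_t=\xi_\ell*\mu_t$ and $\mu^L_t=\xi_L*\mu_t$. The errors in the strategies and in the density are
\[
\mathcal D=\av{|\delta^i|^2}=\av{|\delta^{i^*}|^2},\qquad\mathcal E=\E\int_0^T\|\mu^\ell_t-m(t)\|_2^2\,dt.
\]

\begin{theorem}[Law of large numbers]\label{th:lln}
For every $\Lambda$-regular profile,
\[
\sup_{t\le T}\E\big[\mathbf d(\mu_t,m(t))^2\big]\le36\,\mathcal D+CN^{-5\theta},\qquad\lambda\,\mathcal E\le36\,e^{3\kappa/2}\,\mathcal D+CN^{-5\theta}.
\]
\end{theorem}

The proof has four parts. Subsection \ref{sub:three} shows that only binary encounters matter, and Subsection \ref{sub:ito} deduces an approximate It\^o formula. Subsection \ref{sub:moll} compares the densities at the scales $\ell$ and $L$. Subsection \ref{sub:lim} concludes by an entropy estimate.

\subsection{Encounters of more than two players}\label{sub:three}

\begin{lemma}[Comparison with free motion]\label{lem:comp}
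Let $\Phi\ge0$ depend on the paths of at most four players. If $\E_0\Phi^2\le CN^2$ and $\E_0\Phi\le Cx$ for some $x\ge N^{-4}$, then $\E\Phi\le CN^{5\theta}x$.
\end{lemma}

\begin{proof}
Let $I$ be the set of these players, $\mathcal M=\sum_{i\in I}\int\alpha^i\cdot dW^i$ and $\mathcal Z=\exp(-\mathcal M_T-\frac12\langle\mathcal M\rangle_T)$. Under $\mathcal Z\cdot\PP$ the players in $I$ are uncontrolled, so their paths have the same joint law as under $\PP_0$. Let $k=(2-\theta)/\theta$. H\"older's inequality and interpolation between $L^1$ and $L^2$ give
\[
\E\Phi\le\big(\E_0\Phi^{1+1/k}\big)^{\frac k{k+1}}\big(\E\mathcal Z^{-k}\big)^{\frac1{k+1}}\le(\E_0\Phi)^{1-\theta}(\E_0\Phi^2)^{\theta/2}\big(\E\mathcal Z^{-k}\big)^{\frac1{k+1}}.
\]
Since $\exp(2k\mathcal M-2k^2\langle\mathcal M\rangle)$ is a martingale, the Cauchy--Schwarz inequality yields
\[
(\E\mathcal Z^{-k})^2\le\E\exp\big((2k^2+k)\langle\mathcal M\rangle_T\big).
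\]
As $2k^2+k\le10\,\theta^{-2}$ and $|I|\le4$, the right side is at most $\Lambda$. Finally, $x^{1-\theta}N^\theta\le N^{5\theta}x$.
\end{proof}

The influence on $i$ of the players other than her partner is measured by
\[
B^i=\sum_{j\in A_t\setminus\{i,i^*\}}|\nabla h_{ij}|,\qquad H^i=1\wedge\sum_{j\in A_t\setminus\{i,i^*\}}h_{ij}.
\]
We also put $\Xi_t=\frac1N\sum_{i\in A_t}(1-p^i_t)\in[0,1]$.

\begin{lemma}\label{lem:three}
We have $\av{|q^i|^2+(\rho^i)^2}\le CN^{5\theta}$. Each of the following quantities is at most $C\ell^{5/6}$:
\[
\av{|q^i|+(B^i)^2+(H^i+\Xi)|q^i|^2},\qquad\sup_t\E\,\Xi_t,\qquad\PP(\tau_i=0),\qquad\E\sum_{0<t<\tau_i}|p^i_t-p^i_{t-}|.
\]
\end{lemma}

\begin{proof}
Under $\PP_0$ the players are independent and have bounded densities. Put $a_{ij}=|\nabla h_{ij}|\one_{\{t<\tau_{ij}\}}$. It\^o's formula for $h_{ij}$ and for $h_{ij}^2$ up to $\tau_{ij}$, together with \eqref{eq:h} and \eqref{eq:hint}, gives
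\begin{equation}\label{eq:hit}
\PP_0(\tau_{ij}\le T)\le\frac CN,\qquad\E_0\Big[\int_t^Ta_{ij}^2\,\Big|\,\mathcal F_t\Big]\le C.
\end{equation}
By \eqref{eq:khas}, $\int_0^Ta_{ij}^2$ has a bounded second moment under $\PP_0$. Hence Lemma \ref{lem:comp} applies to the time integral of each summand in the inequalities below. In them $i$ is active, $i,j,k$ are distinct, and the sums run over all players, active or not. On the right we give the order of the $\PP_0$-expectation of the bound, computed from \eqref{eq:hint}.
\begin{align*}
|q^i|^2&\le\textstyle\sum_ja_{ij}^2&&1\\
(\rho^i)^2&\le\textstyle C+2N^{-2}\sum_{j,k}\eta_{ij}\eta_{ik}&&1\\
|q^i|&\le\textstyle\sum_ja_{ij}&&\ell\\
(B^i)^2&\le\textstyle\sum_{j,k}a_{ij}a_{ik}+\sum_ja_{ij}^2\one_{\{|X^i-X^j|>r\}}&&\ell^2+\ell\\
&\quad\textstyle+\sum_{j,k}a_{ij}^2\big(\one_{\{|X^k-X^i|\le r\}}+\one_{\{|X^k-X^j|\le r\}}\big)&&Nr^d\\
H^i|q^i|^2&\le\textstyle\sum_{j,k}a_{ij}^2h_{ik}&&\ell^2\\
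\Xi|q^i|^2&\le\textstyle\frac2N\sum_ja_{ij}^2+\frac1N\sum_{j,k}\sum_{l\ne k}a_{ij}^2h_{kl}&&N^{-1}+\ell^2
\end{align*}
For $(B^i)^2$ we used that two active players within distance $r$ are partners unless a third player is within distance $r$ of one of them. In the last line one integrates over $X^k$ first. In view of \eqref{eq:scales2}, this proves the bounds on the averages.

Next, $(1-p^i_t)\one_{\{t<\tau_i\}}\le\sum_jh_{ij}(t)$ and $\one_{\{\tau_i=0\}}\le\sum_jh_{ij}(0)$. These sums have $\PP_0$-expectation $O(\ell^2)$. Finally, before $\tau_i$ the process $p^i$ jumps only when other players collide. By \eqref{eq:tau}, its total jump is at most $\sum_{j,k}\one_{\{\tau_{jk}\le T\}}h_{ij}(\tau_{jk})$. Conditioning on the paths $X^j,X^k$ and using \eqref{eq:hit}, we see that each summand has $\PP_0$-expectation $O(\ell^2/N^2)$. Lemma \ref{lem:comp} completes the proof.
\end{proof}

Call a family $(\phi^i)$ \emph{small} if $\av{|\phi^i|^2}\le C\ell^{5/6}$, and \emph{tame} if $\av{|\phi^i|^2}\le C\ell^{-1/6}$. By Lemma \ref{lem:three} and regularity,
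\begin{equation}\label{eq:smalltame}
\begin{aligned}
&B^i,\quad1-p^i,\quad\Xi,\quad H^iq^i,\quad H^{i^*}q^i,\quad\Xi q^i&&\text{are small},\\
&1,\quad\alpha^i,\quad\alpha^{i^*},\quad\delta^i,\quad\delta^{i^*},\quad q^i,\quad\rho^i&&\text{are tame}.
\end{aligned}
\end{equation}
The product of a small and a tame family has average $O(\ell^{1/3})$.

\subsection{An approximate It\^o formula}\label{sub:ito}
A family of processes $\mathcal N^i=\mathcal V^i+\mathcal M^i$, started at zero and stopped at $T\wedge\tau_i$, is \emph{negligible} if $\mathcal V^i$ has finite variation, $\mathcal M^i$ is a continuous martingale, and
\[
\frac1N\sum_i\E\big[\text{total variation of }\mathcal V^i\big]\le C\ell^{1/3},\qquad\frac1N\sum_i\E\langle\mathcal M^i\rangle_T\le C\ell^{5/6}.
\]
We write $\simeq$ for equality up to a negligible family. Put
\[
e^i=q^i\cdot(\delta^i-\delta^{i^*}),\qquad\mathcal L^i=\partial_t+\tfrac12\Delta+(\bar b+\delta^i)\cdot\nabla.
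\]

\begin{lemma}\label{lem:ito}
Let $f(t,x,p)$ have $C^3$ norm at most one on $[0,T]\times\T^d\times[0,1]$. Let $f^1$ and $f^1_p$ be the values of $f$ and $f_p$ at $p=1$. Then, on $[0,T\wedge\tau_i]$,
\begin{equation}\label{eq:ito}
\begin{aligned}
df(t,X^i,p^i)\simeq{}&\big[\mathcal L^if^1-\lambda\rho^if^1_p+(f_{pp}+2s^if_p)|q^i|^2-f_pe^i\big]dt\\
&+\nabla f^1\cdot dW^i-f_p\,q^i\cdot(dW^i-dW^{i^*}),
\end{aligned}
\end{equation}
with constants that do not depend on $f$.
\end{lemma}

\begin{proof}
Let $p^{i,j}$ and $p^{i,jk}$ be the product $p^i$ with one or two factors removed. Between collisions, with sums over active players other than $i$,
\[
dp^i=-\sum_jp^{i,j}\Big(\nabla h_{ij}\cdot(dX^i-dX^j)+\frac{\lambda_N}N\eta_{ij}\,dt\Big)+\frac12\sum_{j\ne k}p^{i,jk}\,\nabla h_{ij}\cdot\nabla h_{ik}\,dt.
\]
The jumps are negligible by Lemma \ref{lem:three}. The last sum is at most $B^i(2|q^i|+B^i)$ in absolute value. Since $1-p^{i,j}\le1-p^i$, the terms in $\eta_{ij}$ add up to $-\lambda\rho^i$, with an error bounded by $C(1-p^i)\rho^i+C\ell^2(1+\rho^i)$.

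The gradient terms with $j\ne i^*$ give a martingale whose bracket has rate at most $2(B^i)^2$, and a drift bounded by
\[
(C+|\alpha^i|)B^i+\sum_{j\ne i,i^*}|\nabla h_{ij}||\alpha^j|.
\]
After summation over $i$, the last term becomes $\sum_jB^j|\alpha^j|$. In the gradient term with $j=i^*$, we have $1-p^{i,i^*}\le H^i$, and the contribution of $b$ is $O(|q^i|)$. By \eqref{eq:smalltame},
\[
dp^i\simeq-\big(q^i\cdot(\alpha^i-\alpha^{i^*})+\lambda\rho^i\big)dt-q^i\cdot(dW^i-dW^{i^*}),
\]
and the discarded martingale has a bracket of rate at most $C((B^i)^2+|H^iq^i|^2)$.

By \eqref{eq:abar}, $-q^i\cdot(\alpha^i-\alpha^{i^*})=(s^i+s^{i^*})|q^i|^2-e^i+O(|q^i|)$. Since $p^i$ and $p^{i^*}$ share the factor $1-h_{ii^*}$, we have $|s^i-s^{i^*}|\le C(r+H^i+H^{i^*})$. Therefore
\[
dp^i\simeq\big(2s^i|q^i|^2-e^i-\lambda\rho^i\big)dt-q^i\cdot(dW^i-dW^{i^*}),\qquad d\langle p^i\rangle\simeq2|q^i|^2dt,\qquad d\langle X^i,p^i\rangle\simeq0.
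\]
Now apply It\^o's formula to $f$. In $\partial_tf$, $\nabla f$, $\Delta f$ and $\rho^if_p$, replace $p^i$ by $1$. The resulting errors are bounded by $1-p^i$ times a tame family in the drift, and by $C(1-p^i)$ in the integrand of the martingale. Finally, $b+\alpha^i=\bar b+\delta^i+O(|q^i|)$.
\end{proof}

The \emph{approximate reward} of player $i$ is $v^i=\Psi(z,p^i)\in[0,\kappa]$. It vanishes from $\tau_i$ on, and
\begin{equation}\label{eq:vend}
0\le\Gamma^i-v^i_{T\wedge\tau_i}\le C(1-p^i_T)\one_{\{T<\tau_i\}}.
\end{equation}
Apply Lemma \ref{lem:ito} to $\Psi(z(t,x),p)$. By \eqref{eq:z} and \eqref{eq:ident}, the drift in \eqref{eq:ito} is
\[
\tfrac12|\nabla z|^2+\tfrac12|s^iq^i|^2+\delta^i\cdot\ba^i+s^iq^i\cdot\delta^{i^*}+\lambda F(z)(m-\rho^i).
\]
The first two terms equal $\frac12|\ba^i|^2+O(|q^i|)$. Hence
\begin{equation}\label{eq:v}
dv^i\simeq\Big[\tfrac12|\alpha^i|^2-\tfrac12|\delta^i|^2+s^iq^i\cdot\delta^{i^*}+\lambda F(z)(m-\rho^i)\Big]dt+\ba^i\cdot dW^i+s^iq^i\cdot dW^{i^*}.
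\end{equation}

\subsection{Estimates on mollified empirical measures}\label{sub:moll}
For a family $(\phi^i)$, define the random field
\[
\{\phi\}_t(y)=\frac1N\sum_{i\in A_t}\phi^i_t\,\xi_L(y-X^i_t).
\]
Thus $\{1\}=\mu^L$. We write $\{R\rho\}$ for the field built from $R(z(t,X^i_t))\rho^i_t$.

\begin{lemma}\label{lem:moll}
We have
\[
\E\int_0^T\Big(\|\mu^\ell-\mu^L\|_2^2+\big\|\{R\rho\}-R(z)(\mu^L)^2\big\|_1\Big)dt\le CL^{1/4}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1.} We show that, for $|y|\le L$,
\begin{equation}\label{eq:shift}
\E\int_0^T\|\mu^\ell(\cdot+y)-\mu^\ell\|_2^2\,dt\le CN^{5\theta}L^{1/2}=CL^{1/4}.
\end{equation}
Let $\mathcal G$ be the Green function of $-\Delta$ on $\T^d$, and let $\mathcal K=\eta*(2\mathcal G-\mathcal G(\cdot+y)-\mathcal G(\cdot-y))$. The bounds $|D^n\mathcal G(x)|\le C|x|^{2-d-n}$, $n=1,2$, give $\|\mathcal K\|_{W^{1,1}}\le CL^{1/2}$ and $\|\mathcal K\|_{C^1}\le C\ell^{-d}$. With $\mathcal K_{ij}=\mathcal K(X^i-X^j)$,
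\[
\|\mu^\ell(\cdot+y)-\mu^\ell\|_2^2=-\frac1{N^2}\sum_{i,j\in A_t}\Delta\mathcal K_{ij}.
\]
The diagonal contributes $O(\ell^{-d}/N)$. For $i\ne j$ and $\tau=T\wedge\tau_i\wedge\tau_j$, It\^o's formula gives
\[
-\E\int_0^\tau\Delta\mathcal K_{ij}\,dt\le\E|\mathcal K_{ij}(0)|+\E|\mathcal K_{ij}(\tau)|+\E\int_0^\tau|\nabla\mathcal K_{ij}|\big(C+|\alpha^i|+|\alpha^j|\big)dt.
\]
By \eqref{eq:tau}, $\tau$ is one of the times $T$, $\tau_{ij}$, $\tau_{ik}$, $\tau_{jk}$ with $k\ne i,j$. Under $\PP_0$, independence and \eqref{eq:hit} give the following bounds on the expectations:
\begin{itemize}
\item $CL^{1/2}$ for $|\mathcal K_{ij}|$ at a fixed time;
\item $C\ell^{-d}/N$ for $\one_{\{\tau_{ij}\le T\}}|\mathcal K_{ij}(\tau_{ij})|$;
\item $CL^{1/2}/N$ for $\one_{\{\tau_{ik}\le T\}}|\mathcal K_{ij}(\tau_{ik})|$, and likewise with $\tau_{jk}$.
\end{itemize}
By Lemma \ref{lem:comp}, the two boundary terms are at most $CN^{5\theta}L^{1/2}$. By the Cauchy--Schwarz inequality and the same lemma, the average of the last term over $i,j$ is at most
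\[
C\,\Big\langle\!\!\Big\langle\Big(\frac1N\sum_{j\ne i}|\nabla\mathcal K_{ij}|\Big)^2\Big\rangle\!\!\Big\rangle^{1/2}\le C\big(N^{5\theta}L+\ell^{-2d}/N\big)^{1/2}.
\]
This proves \eqref{eq:shift}.

\emph{Step 2.} We have $\|\xi_L*\mu^\ell-\mu^L\|_\infty\le C\ell L^{-d-1}$. Together with \eqref{eq:shift}, this bounds the first term of the statement. For the second, write
\[
\{\rho\}(y)=\iint\xi_L(y-x)\,\xi_\ell(x-x')\,\mu^\ell(x')\,dx'\,\mu(dx).
\]
Replacing $\xi_L(y-x)$ by $\xi_L(y-x')$ turns this into $\xi_L*(\mu^\ell)^2$, with an error at most $C\ell L^{-d-1}\|\mu^\ell\|_2^2$. Here $\E\int_0^T\|\mu^\ell\|_2^2=\av{\rho^i}\le CN^{5\theta}$. Next,
\[
\big\|\xi_L*(\mu^\ell)^2-(\xi_L*\mu^\ell)^2\big\|_1=\frac12\iint\xi_L(y)\,\xi_L(y')\,\|\mu^\ell(\cdot-y)-\mu^\ell(\cdot-y')\|_2^2\,dy\,dy',
\]
which is controlled by \eqref{eq:shift}. Finally,
\[
\|(\xi_L*\mu^\ell)^2-(\mu^L)^2\|_\infty\le C\ell L^{-2d-1},\qquad\|\{R\rho\}-R(z)\{\rho\}\|_1\le CL\|\mu^\ell\|_2^2.
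\]
By \eqref{eq:scales2}, all these errors contribute $O(L^{1/4})$.
\end{proof}

\subsection{Identification of the limit}\label{sub:lim}

\begin{proof}[Proof of Theorem \ref{th:lln}]
\emph{Step 1: the weighted densities.} Define
\[
\sigma=\{\chi\},\qquad\pi=\{\chi(1-\chi)\},\qquad Q=\{\chi_p^2|q|^2\},\qquad D=\big\{(|\delta^i|+|\delta^{i^*}|)^2\big\}.
\]
Since $1-\chi\le C(1-p)$, the nonnegative fields $\mu^L-\sigma$ and $\pi$ are $O(\Xi)$ in $L^1$ and $O(L^{-d-n}\Xi)$ in $C^n$ for $n\le2$. Also, $\{|\chi_pe|\}\le\sqrt{QD}$.

Fix $y$, and apply Lemma \ref{lem:ito} to $\chi\,\xi_L(y-x)$ and to $\chi(1-\chi)\,\xi_L(y-x)$. These functions have $C^3$ norm $O(L^{-d-3})$. They vanish at $p=0$, so $\sigma$ and $\pi$ are averages of the corresponding stopped processes. By \eqref{eq:ident}, $d\sigma=\mathcal B_1dt+d\mathcal N_1$ and $d\pi=\mathcal B_2dt+d\mathcal N_2$, where
\begin{align*}
\mathcal B_1&=\tfrac12\Delta\mu^L-\dv\{\bar b+\delta\}-\lambda\{R\rho\}-\{\chi_pe\},\\
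\mathcal B_2&=\lambda\{R\rho\}-2Q-\{(1-2\chi)\chi_pe\}\le\lambda\{R\rho\}-Q+\tfrac14D.
\end{align*}
Uniformly in $y$, the finite variation parts of $\mathcal N_1$ and $\mathcal N_2$ have expected total variation $O(L^{-d-3}\ell^{1/3})$, and their martingale parts have expected bracket $O(L^{-2d-6}\ell^{5/6})$. The explicit martingales of \eqref{eq:ito} are included here. Indeed, each $W^i$ occurs in the formulas of at most two players, so their average has expected bracket $O(L^{-2d-2}N^{5\theta-1})$.

Put $\mathcal J=\{\chi(\bar b+\delta)\}-\bar b\,\sigma$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:J}
|\mathcal J|^2\le2\sigma\big(\{|\delta|^2\}+CL^2\mu^L\big).
\end{equation}
By Lemma \ref{lem:moll} and \eqref{eq:smalltame}, with $R=R(z(t,y))$,
\begin{equation}\label{eq:B}
\begin{aligned}
\mathcal B_1&=\tfrac12\Delta\sigma-\dv(\bar b\,\sigma+\mathcal J)-\lambda R\sigma^2-\{\chi_pe\}+\mathcal R_1,\\
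\mathcal B_2&\le\lambda R\sigma^2-Q+\tfrac14D+\mathcal R_2,
\end{aligned}
\end{equation}
where $\E\int_0^T(\|\mathcal R_1\|_1+\|\mathcal R_2\|_1)\,dt\le CL^{1/4}$.

\emph{Step 2: the entropy.} Let $S(\nu)=(\nu-1)^2/(\nu+1)$. For $\nu\ge0$ we have $S'=(\nu-1)(\nu+3)/(\nu+1)^2$ and $S''=8/(\nu+1)^3$. Consequently
\begin{equation}\label{eq:S}
|S'|\le3,\qquad\nu S''\le2,\qquad(\nu S')^2\le2(\nu-1)^2,\qquad(\nu^2-\nu)S'+S\ge(\nu-1)^2.
\end{equation}
Set $\nu=\sigma/m$, $\varphi=S'(\nu)$ and
\[
\mathcal H_t=\int_{\T^d}\Big(mS(\nu)+\tfrac14\pi\varphi^2\Big)dy.
\]
Apply It\^o's formula for each $y$, take expectations, and integrate in $y$. The first two derivatives of the integrand in $(\sigma,\pi)$ are $O(L^{-d})$. So $\mathcal N_1$ and $\mathcal N_2$, including their brackets and jumps, contribute $O(L^{-3d-6}\ell^{1/3})=O(L)$. The part of the drift in which $\varphi^2$ is differentiated carries the factor $\pi$. By the formula for $\mathcal B_1$ in Step 1, it is bounded by
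\[
CL^{-2d-2}\,\Xi\,\Big(1+\frac1N\sum_{i\in A_t}\big(|\delta^i|+\rho^i+|q^i|(|\delta^i|+|\delta^{i^*}|)\big)\Big).
\]
By \eqref{eq:smalltame}, it also contributes $O(L)$. The remaining drift is
\[
\int_{\T^d}\Big(\varphi\,\mathcal B_1+(S-\nu S')\,\partial_tm+\tfrac14\varphi^2\mathcal B_2\Big)dy.
\]
Insert \eqref{eq:B} and the equation for $m$. The remainders contribute $O(L^{1/4})$, because $\varphi$ is bounded. After integration by parts, and by \eqref{eq:J} and \eqref{eq:S}, the diffusion and transport terms give
\[
-\frac12\int mS''|\nabla\nu|^2+\int S''\,\nabla\nu\cdot\mathcal J\le\frac12\int\frac{S''|\mathcal J|^2}m\le\frac2N\sum_{i\in A_t}|\delta^i|^2+CL^2.
\]
By \eqref{eq:S}, the reaction terms give, pointwise,
\[
-\lambda Rm^2\big((\nu^2-\nu)S'+S\big)+\tfrac14\lambda R\,\varphi^2\sigma^2\le-\tfrac12\lambda R\,(\sigma-m)^2.
\]
The other terms are bounded by
\[
|\varphi|\sqrt{QD}-\tfrac14\varphi^2Q+\tfrac1{16}\varphi^2D\le\tfrac{25}{16}D,\qquad\text{and}\qquad\int D\le\frac4N\sum_{i\in A_t}|\delta^i|^2.
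\]
Altogether, for every $t\le T$,
\begin{equation}\label{eq:H}
\E\mathcal H_t+\frac\lambda2\,\E\int_0^t\!\!\int_{\T^d}R\,(\sigma-m)^2\le\E\mathcal H_0+9\,\mathcal D+CL^{1/4}.
\end{equation}

\emph{Step 3: conclusion.} We have $\mathcal H_0\le\|\sigma_0-m_0\|_1+C\,\Xi_0$. The initial positions are independent with law $m_0$, so Lemma \ref{lem:three} gives $\E\mathcal H_0\le C(L+L^{-d}N^{-1/2}+\ell^{5/6})\le CL$. Since $mS(\nu)=(\sigma-m)^2/(\sigma+m)$ and $\int(\sigma+m)\le2$, we have $\|\sigma-m\|_1^2\le2\mathcal H$. Hence
\[
\mathbf d(\mu_t,m(t))\le L+C\,\Xi_t+\sqrt{2\mathcal H_t},
\]
and the first bound follows from \eqref{eq:H}. The second follows from \eqref{eq:H}, from $R\ge e^{-3\kappa/2}$, and from $\E\int_0^T\|\mu^\ell-\sigma\|_2^2\le CL^{1/4}$, which is a consequence of Lemma \ref{lem:moll}.
\end{proof}

\section{Approximate Nash equilibria from the mean field game}\label{sec:approx}

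To obtain a regular profile for every $\kappa$, we give each player an energy budget $M\ge1$. Define
\[
T_i=\inf\Big\{t:\int_0^t|\ba^i|^2\ge M\Big\},\qquad\alpha^{M,i}_t=\ba^i_t\,\one_{\{t<T_i\}}.
\]

\begin{theorem}\label{th:approx}
Assume (H1)--(H4), and let $(u,m)$ be any solution of \eqref{eq:mfg}. For every $\gamma>0$ there are $M$ and $N_0$ such that, for $N\ge N_0$, the profile $\bm\alpha^M$ is a $\gamma$-Nash equilibrium and
\[
\sup_{t\le T}\E\,\mathbf d(\mu_t,m(t))\le\gamma,\qquad\max_i\Big|J_i(\bm\alpha^M)-\int_{\T^d}u(0)\,m_0\Big|\le\gamma.
\]
\end{theorem}

\begin{proof}
The profile $\bm\alpha=\bm\alpha^M$ is regular with $\Lambda=\exp(40M\theta^{-2})$. It is symmetric, so the averaged bounds of Section \ref{sec:particles} hold for player $1$. In this proof $C'$ denotes constants independent of $M$ and $N$, and $o(1)$ denotes terms that vanish as $N\to\infty$ with $M$ fixed. Put $\tau=T\wedge\tau_1$ and $\bar z=\int z(0)\,m_0$.

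\emph{Step 1: the budget is rarely exhausted.} Here $\delta^i=-\ba^i\one_{\{t\ge T_i\}}$, so $|e^i|\le2\bar s|q^i|^2+C'|q^i|$. Apply Lemma \ref{lem:ito} to $f=1-e^{-kp}$ with $k=4\bar s+1$. The drift is at most $-ke^{-k}|q^1|^2+C'|q^1|$, and $0\le f\le1$. For a stopping time $T'$ we get
\[
\E\int_{T'\wedge\tau}^\tau\big(|q^1|^2+|\ba^1|^2\big)dt\le C'\,\PP(T'<\tau)+o(1).
\]
The choice $T'=0$ and Markov's inequality give $\PP(T_1<\tau)\le C'/M+o(1)$. The choice $T'=T_1$ then gives $\mathcal D\le C'/M+o(1)$. By Theorem \ref{th:lln},
\begin{equation}\label{eq:step1}
\sup_t\E\,\mathbf d(\mu_t,m(t))+\E\int_0^\tau|\rho^1-m|\,dt\le C'M^{-1/2}+o(1).
\end{equation}
For the second term we used $\frac1N\sum_{i\in A_t}|\rho^i-m(t,X^i_t)|\le\int\mu^\ell|\mu^\ell-m|+C'\ell$.

\emph{Step 2: the cost of the profile.} Take expectations in \eqref{eq:v}, and use \eqref{eq:vend}, Lemma \ref{lem:three} and Step 1. We obtain
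\begin{equation}\label{eq:step2}
|\kappa-J_1(\bm\alpha)-\bar z|\le C'M^{-1/2}+o(1).
\end{equation}

\emph{Step 3: deviations.} Let player $1$ use $\beta$, and let $\PP^\beta$ be the resulting law. We may assume that $\E^\beta\int_0^T|\beta|^2\le2\kappa$, since otherwise $\beta$ is worse than the zero strategy. The relative entropy of $\PP^\beta$ with respect to $\PP$ is
\[
\tfrac12\E^\beta\int_0^T|\beta-\alpha^1|^2dt\le2\kappa+M.
\]
Hence events of $\PP$-probability $o(1)$ have $\PP^\beta$-probability $o(1)$, uniformly in $\beta$.

If $1$ has a partner, then $\delta^{1^*}$ equals either $0$ or $-(\nabla z(t,X^{1^*})+s^{1^*}q^1)$. In all cases $s^1q^1\cdot\delta^{1^*}\le C'|q^1|$. Let $\mathcal N$ be the negligible process in \eqref{eq:v} for $i=1$, plus $C'\int|q^1|\,dt$. It does not depend on $\beta$, its jumps are those of $v^1$, and $\sup_t|\mathcal N_t|\to0$ in $\PP$-probability. Choose $c_N\to0$ such that the event $\Omega_N=\{\sup_t|\mathcal N_t|>c_N\}$ has $\PP$-probability $o(1)$, and put
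\[
\tilde\tau=\tau\wedge\inf\{t:|\mathcal N_t|>c_N\},\qquad\Upsilon=\int_0^{\tilde\tau}(m-\rho^1)_+\,dt\le C'.
\]
Then $|\mathcal N_{\tilde\tau}|\le c_N+\kappa\one_{\Omega_N}$.

Identity \eqref{eq:v} also holds $\PP^\beta$-almost surely, and under $\PP^\beta$ the process $W^1$ has drift $\beta-\alpha^1$. Since
\[
\tfrac12|\alpha^1|^2-\tfrac12|\delta^1|^2+\ba^1\cdot(\beta-\alpha^1)=\tfrac12|\beta|^2-\tfrac12|\beta-\ba^1|^2,
\]
optional stopping gives
\begin{equation}\label{eq:dev}
\E^\beta\Big[v^1_{\tilde\tau}-\frac12\int_0^{\tilde\tau}|\beta|^2\Big]+\frac12\E^\beta\int_0^{\tilde\tau}|\beta-\ba^1|^2\le\bar z+\lambda\kappa\,\E^\beta\Upsilon+o(1).
\end{equation}
In particular, $\E^\beta\int_0^{\tilde\tau}|\beta-\ba^1|^2\le C'+o(1)$. As $\alpha^1\in\{0,\ba^1\}$, the relative entropy of $\PP^\beta$ with respect to $\PP$ on $\mathcal F_{\tilde\tau}$ is at most $C'+o(1)$, with $C'$ independent of $M$. For every $n\ge1$, the entropy inequality and \eqref{eq:step1} then give
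\[
\E^\beta\Upsilon\le\frac{C'+o(1)+\log\E e^{n\Upsilon}}n\le\frac{C'}n+C'e^{nC'}M^{-1/2}+o(1).
\]
By \eqref{eq:vend}, $\Gamma^1\le v^1_{\tilde\tau}+\kappa\one_{\Omega_N}+C'(1-p^1_T)\one_{\{T<\tau_1\}}$. The last two terms are bounded and tend to zero in $\PP$-probability, so their $\PP^\beta$-expectations are $o(1)$. Thus \eqref{eq:dev} yields, uniformly in $\beta$,
\[
\kappa-J_1([\bm\alpha^{-1},\beta])\le\bar z+\frac{C'}n+C'e^{nC'}M^{-1/2}+o(1).
\]
Compare this with \eqref{eq:step2}, and choose first $n$, then $M$, then $N$ large.
\end{proof}

\section{Convergence of Nash equilibria}\label{sec:conv}

\begin{theorem}\label{th:main}
There is $\kappa_0>0$, depending only on $d$, such that the following holds under (H1)--(H4) when $\kappa\le\kappa_0$.
\begin{itemize}
\item[(i)] System \eqref{eq:mfg} has exactly one solution $(u,m)$.
\item[(ii)] Every $\Lambda$-regular profile, with mean Nash gap $\bar\gamma$, satisfies
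\begin{multline*}
\sup_{t\le T}\E\big[\mathbf d(\mu_t,m(t))^2\big]+\frac1N\sum_i\E\big|\kappa-Y^i_0-u(0,X^i_0)\big|^2\\
+\frac1N\sum_i\E\int_0^{T\wedge\tau_i}|\alpha^i_t-\ba^i_t|^2dt\le C\big(\bar\gamma+N^{-5\theta}\big).
\end{multline*}
\item[(iii)] For every Nash equilibrium, the left side in (ii) is at most $CN^{-5\theta}$, where $C$ depends only on the data.
\end{itemize}
\end{theorem}

The remaining ingredient is a bound in the direction opposite to Theorem \ref{th:lln}. Put $w^i=Y^i-v^i$. Then $|w^i|\le\kappa$, and $w^i$ vanishes from $\tau_i$ on.

\begin{proposition}\label{prop:back}
There are absolute constants $\kappa_1,C_1>0$ such that, for $\kappa\le\kappa_1$, every $\Lambda$-regular profile satisfies
\[
\frac1N\sum_i\E(w^i_0)^2+\mathcal D\le C_1\big(\kappa^2\lambda\,\mathcal E+\bar\gamma\big)+C\ell^{1/3}.
\]
\end{proposition}

\begin{proof}
In this proof $c_0$ and $C_0$ denote positive absolute constants, and $\kappa\le\frac12$.

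\emph{Step 1: the equation for $w^i$.} Let $\hat m=\xi_\ell*m$, so that $|\hat m-m|\le C\ell$. Subtracting \eqref{eq:v} from \eqref{eq:Y}, we get
\[
dw^i\simeq\Big[\tfrac12|\delta^i|^2-G^i-s^iq^i\cdot\delta^{i^*}+\lambda F(z)(\rho^i-\hat m)\Big]dt+\sum_j\zeta^{ij}\cdot dW^j,
\]
where $\zeta^{ij}=Z^{ij}-\ba^i\one_{\{j=i\}}-s^iq^i\one_{\{j=i^*\}}$. Write $|\zeta^i|^2=\sum_j|\zeta^{ij}|^2$. Since $\Pi$ is $1$-Lipschitz and $\Pi\ba^i=\ba^i$, \eqref{eq:Y} gives
\begin{equation}\label{eq:opt}
|\delta^i|^2\le2|\alpha^i-\Pi Z^{ii}|^2+2|\Pi Z^{ii}-\Pi\ba^i|^2\le4G^i+2|\zeta^i|^2.
\end{equation}
It\^o's formula for $(Y^i)^2$ gives $\E\int_0^T\sum_j|Z^{ij}|^2\le\kappa^2+2\kappa\gamma_i\le C$. Hence $\zeta^i$ is tame.

\emph{Step 2: the weight.} Let $\Theta(p)=(1+p)^{-1/2}$, evaluated at $p^i$ unless stated otherwise. We compute $d\big(\Theta\,(w^i)^2\big)$ using Step 1 and Lemma \ref{lem:ito}. The negligible parts contribute $O(\ell^{1/3})$ on average, because $w^i$ is bounded and $\zeta^i,q^i$ are tame. The rest of the drift is $I_1+I_2+I_3$, where
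\begin{align*}
I_1&=\Theta|\zeta^i|^2-2\Theta'w^i\,q^i\cdot(\zeta^{ii}-\zeta^{ii^*})+\Theta''(w^i)^2|q^i|^2-\lambda\Theta'(1)\rho^i(w^i)^2,\\
I_2&=2\Theta w^i\big(\tfrac12|\delta^i|^2-G^i-s^iq^i\cdot\delta^{i^*}\big)+\Theta'(w^i)^2\big(2s^i|q^i|^2-e^i\big),\\
I_3&=2\lambda\Theta\,w^iF(z)(\rho^i-\hat m).
\end{align*}
With $x=|w^i||q^i|/(1+p^i)$, the first three terms of $I_1$ add up to at least
\[
\Theta\big(|\zeta^i|^2-\sqrt2\,x|\zeta^i|+\tfrac34x^2\big),
\]
which is a positive definite form in $(|\zeta^i|,x)$. Since $\Theta'(1)<0$,
\[
I_1\ge c_0\big(|\zeta^i|^2+(w^i)^2|q^i|^2+\lambda\rho^i(w^i)^2\big).
\]
The bounds $|w^i|\le\kappa$, $s^i\le2\kappa$ and $F\le\kappa$ give
\begin{align*}
|I_2|&\le C_0\kappa\big(|\delta^i|^2+|\delta^{i^*}|^2+(w^i)^2|q^i|^2+G^i\big),\\
|I_3|&\le c_0\lambda\rho^i(w^i)^2+C_0\kappa^2\lambda\,(\rho^i-\hat m)^2/\rho^i.
\end{align*}
Here $\rho^i\ge\eta(0)/N>0$. By \eqref{eq:vend} and Lemma \ref{lem:three}, the terminal values $\Theta\,(w^i_{T\wedge\tau_i})^2$ have mean $O(\ell^{5/6})$. Now integrate, average over $i$, and use \eqref{eq:opt} and $\av{|\delta^{i^*}|^2}=\mathcal D$. For $\kappa$ below an absolute constant, $I_1$ absorbs all the terms of $I_2$ except $G^i$, and we obtain
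\[
\frac1N\sum_i\E(w^i_0)^2+\mathcal D\le C_0\kappa^2\lambda\,\av{(\rho^i-\hat m)^2/\rho^i}+C_0\bar\gamma+C\ell^{1/3}.
\]

\emph{Step 3: the source term.} We have $\rho^i-\hat m=\xi_\ell*(\mu^\ell-m)(X^i)$ and $\rho^i=\xi_\ell*\mu^\ell(X^i)$. Moreover $\mu^\ell>0$ wherever $\xi_\ell(X^i-\cdot)>0$. The Cauchy--Schwarz inequality gives
\[
\frac1N\sum_{i\in A_t}\frac{(\rho^i-\hat m)^2}{\rho^i}\le\frac1N\sum_{i\in A_t}\int_{\{\mu^\ell>0\}}\xi_\ell(X^i-y)\frac{(\mu^\ell-m)^2}{\mu^\ell}(y)\,dy\le\|\mu^\ell-m\|_2^2.
\]
Thus $\av{(\rho^i-\hat m)^2/\rho^i}\le\mathcal E$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Choose $\kappa_0\le\min\{\kappa_1,\theta^2/160\}$ such that $36\,C_1\kappa_0^2\,e^{3\kappa_0/2}\le\frac12$. Let $(u,m)$ be any solution. Proposition \ref{prop:back} and Theorem \ref{th:lln} give
\[
\frac1N\sum_i\E(w^i_0)^2+\mathcal D\le\tfrac12\mathcal D+C_1\bar\gamma+CN^{-5\theta}.
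\]
Since $\mathcal D$ is finite, this bounds the left side. The bound on $\mathbf d(\mu_t,m(t))$ follows from Theorem \ref{th:lln}. Also, $|v^i_0-z(0,X^i_0)|\le C(1-p^i_0)$, and the average over $i$ of $\E(1-p^i_0)$ is $O(\ell^{5/6})$ by Lemma \ref{lem:three}. This proves (ii) for the given solution, and (iii) follows from Lemma \ref{lem:reg}.

For (i), existence is Theorem \ref{th:exMFG}. Given two solutions, apply (iii) to each of them along the equilibria of Theorem \ref{th:exN}. The two densities are limits of the same empirical measures, so they coincide. The two value functions then solve the same semilinear parabolic equation with the same terminal condition, and they coincide by the comparison principle.
\end{proof}

The part of the strategy used for dodging disappears in $L^1$, but its energy does not.

\begin{corollary}\label{cor:energy}
Let $\kappa\le\kappa_0$. Along any sequence of Nash equilibria, and more generally of $\Lambda$-regular profiles with $\Lambda$ fixed and $\bar\gamma\to0$,
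\[
\av{|\alpha^i+\nabla u|}\to0,\qquad\av{\tfrac12|\alpha^i+\nabla u|^2}\to\lambda\int_0^T\!\!\int_{\T^d}m^2\big(F(z)-zR(z)\big).
\]
If $g\not\equiv\kappa$, the second limit is positive. In that case $\liminf_N\bar\gamma>0$ for every sequence of profiles bounded by a constant independent of $N$.
\end{corollary}

\begin{proof}
The first limit follows from $|\alpha^i-\nabla z|\le|\delta^i|+\bar s|q^i|$, Theorem \ref{th:main} and Lemma \ref{lem:three}. By \eqref{eq:Y} and Theorem \ref{th:main},
\[
\av{\tfrac12|\alpha^i|^2}=\frac1N\sum_i\E[\Gamma^i-Y^i_0]+O(\bar\gamma)\to\int z(T)\,m(T)-\int z(0)\,m_0.
\]
By \eqref{eq:mfg}, this limit equals $\iint\big(\frac12m|\nabla z|^2+\lambda m^2(F-zR)\big)$. Expand $|\alpha^i|^2$ around $\nabla z$. The cross term vanishes by the first limit, and $\av{|\nabla z|^2}\to\iint m|\nabla z|^2$. This gives the second limit. It is positive when $z\not\equiv0$, because
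\[
F(z)-zR(z)=2R(z)\big(e^{z/2}-1-z/2\big).
\]
Finally, uniformly bounded profiles are regular with a fixed $\Lambda$, and for them the first limit would force the second to vanish.
\end{proof}

\begin{remark}
The smallness of $\kappa$ is used three times: for the regularity of equilibria in Lemma \ref{lem:reg}, for the stability of the two-player encounter in Step 2 of Proposition \ref{prop:back}, and to combine the forward and backward estimates. Theorem \ref{th:approx} shows that \eqref{eq:mfg} describes approximate equilibria for every $\kappa$. Whether it describes all exact equilibria for large $\kappa$ remains open.
\end{remark}

\appendix

\section{Existence of Nash equilibria}\label{app:N}

\begin{proof}[Proof of Theorem \ref{th:exN}]
Fix $N$. For $A\subset[[N]]$, let $D_A$ be the open set of $x\in(\T^d)^N$ such that $|x_i-x_j|>\eps$ for all distinct $i,j\in A$. Let $\mathcal O$ be the disjoint union of the sets $[0,T)\times D_A$. Let $\mathcal C\subset L^2(\mathcal O)$ be the closed convex set of maps $a=(a^1,\dots,a^N)$ with $|a^i|\le K_N$.

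Each $a\in\mathcal C$ defines a profile $\alpha^i_t=a^i(t,A_t,\bm X_t)$, under which $(A_t,\bm X_t)$ is a strong Markov process. Let $y^i_a(t,A,x)$ be the expectation of
\[
(\kappa-g(X^i_T))\one_{\{i\in A_T\}}-\frac12\int_t^T|\alpha^i|^2
\]
when this process starts from $(A,x)$ at time $t$. These functions are bounded uniformly in $a$. They do not depend on the Borel version of $a$, because the uncontrolled process has densities.

Consider a cylinder with compact closure in $[0,T)\times D_A$. By the strong Markov property, $y^i_a$ is given there by the probabilistic solution of the Dirichlet problem for
\[
\partial_ty+\tfrac12\Delta y+\sum_j\big(b(t,x_j)+a^j\big)\cdot\nabla_jy=\tfrac12|a^i|^2,
\]
with bounded Borel boundary data. For smooth boundary data, this probabilistic solution is the $W^{1,2}_p$ solution for every $p<\infty$, by the It\^o--Krylov formula \cite{Kr}. Its interior $W^{1,2}_p$ norms are bounded in terms of $K_N$, $b$ and the supremum of the data \cite{LSU}. The equation and the interior bounds pass to bounded pointwise limits of the boundary data, and hence hold for Borel data. By Sobolev embedding, the gradients $\nabla y^i_a$ are locally H\"older continuous in $\mathcal O$, uniformly in $a$.

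It follows that the map $a\mapsto(\Pi\nabla_iy^i_a)_{i\in[[N]]}$ sends $\mathcal C$ into a compact subset of itself. This map is continuous. Indeed, if $a_n\to a$ almost everywhere, then the Girsanov densities converge in $L^1$. So $y^i_{a_n}\to y^i_a$ pointwise, and the gradients converge locally uniformly by compactness. Schauder's theorem gives a fixed point $a$.

For the corresponding profile, $y^i_a(t,A_t,\bm X_t)-\frac12\int_0^t|\alpha^i|^2$ is a bounded martingale with terminal value $\Gamma^i-\frac12\int_0^T|\alpha^i|^2$. The It\^o--Krylov formula, applied between collisions, identifies its integrands as $Z^{ij}=\nabla_jy^i_a$. Since $\alpha^i=\Pi Z^{ii}$, these processes solve \eqref{eq:bsde} with $G^i=0$. By uniqueness for that equation, $\gamma_i=0$.
\end{proof}

\section{Existence for the mean field game system}\label{app:mfg}

\begin{proof}[Proof of Theorem \ref{th:exMFG}]
We use the Hopf--Cole variables $\psi=e^{\kappa-u}$ and $n=m/\psi$, which are standard for quadratic Hamiltonians \cite{Gu}. System \eqref{eq:mfg} becomes
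\begin{align*}
\big(\partial_t+\tfrac12\Delta+b\cdot\nabla\big)(\psi-1)&=c_1(\psi,n)\,(\psi-1),&\psi(T)&=e^{\kappa-g},\\
\partial_tn-\tfrac12\Delta n+\dv(bn)&=-c_2(\psi,n)\,n,&n(0)&=m_0/\psi(0),
\end{align*}
where
\[
c_1=\lambda n\psi^2\,\frac{F(\log\psi)}{\psi-1},\qquad c_2=\lambda n\psi\,(F+R)(\log\psi).
\]
Both coefficients are smooth and nonnegative for $\psi\ge1$ and $n\ge0$.

Put $n_*=\|m_0\|_\infty\exp(T\|\dv b\|_\infty)$. Consider continuous pairs $(\bar\psi,\bar n)$ with $1\le\bar\psi\le e^\kappa$ and $0\le\bar n\le n_*$. Given such a pair, freeze $c_1$ and $c_2$ at $(\bar\psi,\bar n)$, and solve first the linear equation for $\psi$ and then the one for $n$. The maximum principle gives $1\le\psi\le e^\kappa$ and $0<n\le n_*$. Linear parabolic estimates \cite{LSU} bound $\psi$, and then $n$, in a H\"older space, uniformly in $(\bar\psi,\bar n)$. The map $(\bar\psi,\bar n)\mapsto(\psi,n)$ is therefore compact for the uniform norm, and it is continuous by uniqueness for the linear equations. Schauder's theorem gives a fixed point. Applying the Schauder estimates alternately to $\psi$ and $n$ shows that it is smooth. Then $u=\kappa-\log\psi$ and $m=\psi n$ form a solution.
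\end{proof}

\end{document}
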